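\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\F{\mathbb F}
\def\Qb{\overline{\mathbb Q}}
\def\OC{\mathcal O}\def\PC{\mathcal P}\def\HC{\mathcal H}
\def\Bmu{\mathrm B\mu}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Art}{Art}
\def\rem{\noindent\textit{Remark:~}}

\begin{document}

\title{Selmer groups as torsion in the cohomology of KHT Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
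We show that Selmer groups of Tate twists occur as torsion in the cohomology with constant coefficients of Kottwitz--Harris--Taylor Shimura varieties, at every level. When the division algebra has prime degree, this holds in each odd degree $2a+1\geq 3$ below the middle one. Away from an explicit finite set of primes, the order of the torsion is then divisible by $\zeta_{F^+}(-1)L(-2,\eta)\cdots L(-a,\eta^{a+1})$. As the level shrinks, every Galois cohomology class of $\Q_l/\Z_l(-a)$ of the appropriate sign comes from a torsion class. The proof combines a reciprocity law for abelian schemes with a computation on supersingular cycles.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a CM field $F=F^+E$, with quadratic character $\eta$ over $F^+$, and a division algebra of dimension $d^2$ over $F$ with an involution of the second kind. These data give a tower of Shimura varieties $X_I$ of Kottwitz--Harris--Taylor type, see \S\ref{sec-geo}. They are smooth and projective of dimension $d-1$ over $F$, and their geometric components are quotients of the complex ball.

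Much is known about where the torsion in their cohomology cannot lie. It is absent at large good primes for sufficiently regular coefficients \cite{LS}, and at generic systems of Hecke eigenvalues \cite{B2,CS}. It is also expected to be small \cite{BV}. In the other direction, Boyer constructs torsion classes by shrinking the level at $l$ \cite{B1,B3} and derives automorphic congruences from them. The application proposed in \cite{B1} is to produce elements of Selmer groups. Here we relate torsion classes to Selmer groups directly, with constant coefficients and at an arbitrary level.

Call a class in $H^1(F,\Q_l/\Z_l(-a))$ \emph{odd} if complex conjugation multiplies it by $(-1)^{a+1}$. Let $\Sel_a$ be the group of odd classes which are unramified outside $l$ and trivial at the places above $l$. It is dual to an eigenspace of $K_{2a}(\OC_F)\otimes\Z_l$. The following statement is proved in corollary \ref{coro-main}.

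\begin{thm*}
Let $l>d$ be a prime unramified in $F$. Let $d_1$ be the largest proper divisor of $d$, and let $a\geq1$ satisfy $2a<d-d_1$. Let $X^0$ be a geometric connected component of $X_I$, and $F'$ its field of definition.
\begin{itemize}
\item[(i)] At every level $I$, the group $H^{2a+1}(X^0,\Z_l)$ has a subgroup isomorphic to $\Sel_1\oplus\cdots\oplus\Sel_a$. In particular, the order of its torsion is divisible by the $l$-part of
$$\zeta_{F^+}(-1)\,L(-2,\eta)\,\zeta_{F^+}(-3)\cdots L(-a,\eta^{a+1}).$$
\item[(ii)] There is a natural homomorphism
$$\partial:\bigl(H^{2a+1}(X^0,\Z_l)_{\mathrm{tor}}\bigr)^{\Gal(\overline F/F')}\longrightarrow H^1(F',\Q_l/\Z_l(-a)).$$
For every odd class $s\in H^1(F,\Q_l/\Z_l(-a))$, the restriction of $s$ to $F'$ is of the form $\partial t$ as soon as $I$ is small enough, and for all $I$ if $s\in\Sel_a$. If $s\neq0$, the torsion class $t$ remains non zero in every congruence cover of $X^0$.
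\end{itemize}
\end{thm*}

\noindent\textit{Remarks:}\\
(a) When $d$ is prime the condition on $a$ is $2a<d-1$. In that case, by Clozel \cite{Cl}, $X^0$ has the rational cohomology of a projective space outside the middle degree. The theorem shows that its integral cohomology contains a large part of the even $K$-groups of $\OC_F$.\\
(b) For $F=\Q(\sqrt{-19})$ one has $L(-2,\eta)=-22$. So for $d=7$ there is $11$-torsion in $H^5(X^0,\Z)$, whatever the division algebra and the level. Similarly, $691$ divides $\zeta(-11)$. So there is $691$-torsion in $H^{23}(X^0,\Z)$ if $F^+=\Q$, $691$ is unramified in $F$, and $d$ is a prime with $23<d<691$.\\
(c) Torsion is easy to obtain by pulling back classes from a finite congruence quotient of the fundamental group; see the introduction of \cite{B2}. Such classes die in a congruence cover, unlike those of the theorem.\\
(d) The theorem is a lower bound. We do not claim that these classes exhaust the torsion, and we prove nothing for the primes $l\leq d$ or those ramified in $F$.

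\medskip

Behind the theorem is a statement which holds up to the middle degree for every $d$. Let $h$ be the first Chern class of the tautological line bundle. For $2a\leq d-1$, we attach to an odd class $s\in H^1(F,\Z/l^k(-a))$ a class $z_s\in H^{2a}(X_{I,\overline F},\Z/l^k)$ such that
$$\sigma(z_s)=z_s+s(\sigma)\,h^a\qquad\text{for all }\sigma\in\Gal(\overline F/F),$$
and we show that $h^a$ has order exactly $l^k$. Thus every odd extension of $\Z/l^k$ by $\Z/l^k(-a)$ is a subrepresentation of the cohomology of the tower. Up to the middle degree the classes $z_s$ and $h$ generate a polynomial algebra, which also exists in completed cohomology (corollaries \ref{coro-poly} and \ref{coro-completed}).

The closest earlier work is that of Feng, Galatius and Venkatesh \cite{FGV}. They found the unramified extensions attached to $\zeta(1-2k)$ in the stable homology of the moduli stack of principally polarized abelian varieties. We owe to them the idea of verifying a Galois identity on CM abelian varieties with many automorphisms, and of using $K$-theory to see that this verification suffices. Two further steps are needed here.
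\begin{itemize}
\item In \S\ref{sec-rec} we prove a reciprocity law for abelian schemes with an action of an arbitrary CM field, which allows ramified classes $s$. It uses a relative form of the \'etale Chern classes of Grothendieck and Soul\'e \cite{Gr,So}, in the spirit of Kim's arithmetic Chern--Simons invariants \cite{Kim}.
\item A universal class could vanish on $X^0$, which has fixed dimension and no point with extra automorphisms. The law reduces this question to the non vanishing of $h^a$ modulo $l$. Integration over $X^0$ cannot settle it, because the volume of $X^0$ is divisible by the very $L$-values in the theorem. In \S\ref{sec-ss} we integrate instead over the supersingular cycles of Vollaard and Wedhorn \cite{VW} at an auxiliary inert prime.
\end{itemize}

\section{Notations and background}

We fix $F\subset\Qb\subset\C$, write $c$ for complex conjugation, and put $G_k=\Gal(\Qb/k)$ for a subfield $k$ of $\Qb$. Let $f=[F^+:\Q]$. Throughout, $a\geq1$ is an integer and $l$ is a prime such that
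\begin{equation}\label{hyp}
l\geq 2a+3\quad\text{and}\quad l\text{ is unramified in }F.
\end{equation}
The inequality holds when $l>d$ and $2a\leq d-1$. We put $j=a+1$ and $D=\Q_l/\Z_l$. The letter $m$ denotes a power of $l$, and $\Lambda=\Z/m$, identified with $D[m]$. The ring $\Lambda$ is self-injective, so that
\begin{equation}\label{selfinj}
\Hom_{D(\Lambda)}(C,\Lambda[-i])=\Hom(H^i(C),\Lambda)
\end{equation}
for every complex $C$ of $\Lambda$-modules.

\subsection{Selmer groups of Tate twists}

The cyclotomic character $\omega$ maps each inertia group of $F$ above $l$ onto $\Z_l^\times$. Hence, for $0<|b|\leq a+1$, the module $D(b)$ has no invariants under $G_F$ or under these inertia groups. In particular $H^1(\cdot,\Lambda(-a))=H^1(\cdot,D(-a))[m]$, both over $F$ and over $F_v$ for $v\mid l$.

Complex conjugation acts on cocycles of $G_F$ by $s^c(\sigma)=c\cdot s(c\sigma c)$. Since $l$ is odd, an odd class with values in a twist by $-a$ is represented by a cocycle with $s^c=(-1)^{a+1}s$.

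\begin{propo}\label{prop-K}
(i) $K_{2a}(\OC_F;\Lambda)\simeq H^2(\OC_F[1/l],\Lambda(j))$.

(ii) The group $\Sel_a$ is dual to the $(-1)^j$-eigenspace of $c$ in $K_{2a}(\OC_F)\otimes\Z_l$. Its order is the $l$-part of $L(-a,\eta^{j})$.
\end{propo}

These are known results. Point (i) follows from the Quillen--Lichtenbaum conjecture, proved by Voevodsky and Rost, because $H^0(F,\Lambda(a))=0$; see \cite[VI.8.2]{We}. For (ii), the groups $H^2(F_v,\Z_l(j))$ vanish for $v\mid l$. So Poitou--Tate duality identifies the dual of $\Sel_a$ with the $(-1)^j$-eigenspace of $H^2(\OC_F[1/l],\Z_l(j))\simeq K_{2a}(\OC_F)\otimes\Z_l$. The order is given by the main conjecture \cite{Wi}, see \cite{Kol}; there is no denominator because $H^0(F,D(j))=0$.

\begin{lemma}\label{lem-res}
Let $R$ be one of $\Lambda$, $D$, $\Z_l$, and trivialize the Tate twists over $F^{ab}$. Then restriction
$$\bigoplus_{b=1}^aH^1(F,R(-b))\longrightarrow\Hom(G_{F^{ab}},R)$$
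is injective.
\end{lemma}

\begin{proof}
Choose $\gamma\in\Gal(F^{ab}/F)$ such that $\omega(\gamma)$ is a primitive root modulo $l$. The kernel on the $b$-th summand is $H^1(F^{ab}/F,R(-b))$. As $\gamma$ is central, this group is killed by the unit $\omega(\gamma)^{-b}-1$. The images of the summands lie in eigenspaces of $\gamma$ whose eigenvalues are distinct modulo $l$, so their sum is direct.
\end{proof}

\subsection{Geometry of KHT Shimura varieties}\label{sec-geo}

We work in the setting of \cite{HT} and \cite{B1}. Thus $F$ contains an imaginary quadratic field $E$, and $B$ is a division algebra of dimension $d^2$ over $F$ which at each place is either split or a division algebra. The group $G/\Q$ is the group of similitudes of an involution of the second kind on $B$. It is quasi-split at the primes which do not split in $E$. Its signature is $(1,d-1)$ at the real place given by $F^+\subset\C$, and $(0,d)$ at the others.

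A \emph{level} is a compact open subgroup $I\subset G(\mathbb A^\infty)$ which is sufficiently small in the sense of \cite{HT}. The Shimura variety $X_I$ is smooth and projective over $F$, and its geometric components are defined over $F^{ab}$.

The choice of an $I$-stable $\OC_F$-lattice gives an abelian scheme $A_I\to X_I$ with an action of $\OC_F$. It carries a polarization whose Rosati involution induces $c$ on $\OC_F$. For an embedding $\tau:F\to\Qb$, let $\Lie_\tau$ be the summand of the Lie algebra, over $X_{I,\Qb}$, on which $\OC_F$ acts through $\tau$. The signature condition has two consequences:
\begin{itemize}
\item $\Lie_{\mathrm{id}}\simeq\mathcal L^{\oplus d}$ for a line bundle $\mathcal L$;
\item if $\tau\neq\mathrm{id},c$, then one of $\Lie_\tau$ and $\Lie_{c\tau}$ is zero.
\end{itemize}
We put $h=c_1(\mathcal L)\in H^2(X_{I,\Qb},\Z_l(1))$. When $l>d$ this class is fixed by $G_F$, because $dh=c_1(\Lie_{\mathrm{id}})$.

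\begin{propo}[Clozel \cite{Cl}; see also \cite{HT} VI.2 and \cite{B4}]\label{prop-clozel}
If $2a<d-d_1$, then $H^{2a}(X^0,\Q_l(a))=\Q_l\,h^a$ for each geometric component $X^0$ of $X_I$.
\end{propo}

Indeed, a cohomological automorphic representation of $G$ has a degeneracy depth $e$ dividing $d$, and it only contributes in degrees $\geq d-e$. Those of depth $d$ are characters.

\subsection{Newton classes}

Let $\mathcal V$ be a vector bundle on a stack, a simplicial scheme, or a homotopy pushout of simplicial schemes over $\Z[1/l]$. We write $\nu_i(\mathcal V)\in H^{2i}(\cdot,\Lambda(i))$ for the sum of the $i$-th powers of its Chern roots. This class is pulled back from $\mathrm BGL_r$. It is therefore additive, and satisfies the usual formulas for duals and for twists by line bundles.

We identify a groupoid $P$ with its nerve, so that $Z\times P$ is a simplicial scheme for each scheme $Z$. A local system $M$ of finite projective $\OC_F$-modules on $P$ gives a vector bundle on $\Spec\OC_F\times P$.

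\begin{lemma}[Grothendieck \cite{Gr}]\label{lem-flat}
For such an $M$ and every $\tau$, we have $\nu_a(M\otimes_\tau\C)=0$ in $H^{2a}(P,\Lambda(a))$.
\end{lemma}

\begin{proof}
The class comes from $\Spec F\times P$. So it is fixed by $G_{\tau F}$, which acts through $\omega^a$, and $\omega^a-1$ takes a unit value.
\end{proof}

Put $F_m=F(\mu_m)$, a CM field, and $\mu=\mu_m\subset\OC_{F_m}^\times$. Let $Z$ be a non empty open subscheme of $\Spec\OC_F[1/l]$, and $\pi:Z'\to Z$ its normalization in $F_m$. The map $\pi$ is finite \'etale. Both $Z$ and $Z'$ have $l$-cohomological dimension at most $2$ for locally constant sheaves.

\begin{lemma}\label{lem-RR}
The identity $\nu_j(\pi_*\mathcal W)=\pi_*\nu_j(\mathcal W)$ holds for vector bundles $\mathcal W$, after any base change of $\pi$.
\end{lemma}

\begin{proof}
It suffices to treat the universal case, where the base is the classifying stack $\rho:\mathrm B(\mathrm{Res}_{Z'/Z}GL_r)\to Z$. The sheaves $R^q\rho_*\Lambda$ are locally constant, and zero for odd $q$. The difference of the two sides vanishes on the geometric fibres of $\rho$, where $\pi$ splits. Hence it lies in the subgroup $H^2(Z,R^{2j-2}\rho_*\Lambda(j))$. The involution $\mathcal W\mapsto\mathcal W^\vee$ acts on this subgroup by $(-1)^{j-1}$. It acts on the difference by $(-1)^j$, since $\pi_*$ commutes with duality. As $l$ is odd, the difference is zero.
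\end{proof}

The inclusion $\mu\subset\OC_{F_m}^\times$ defines a line bundle $\xi$ on $Z'\times\Bmu$. Let $x\in H^2(\mu,\Lambda(1))$ be the restriction of $c_1(\xi)$ to the geometric point $F_m\subset\Qb$. Then $x^a$ is a basis of $H^{2a}(\mu,\Lambda(a))$.

\begin{lemma}\label{lem-xi}
Let $\theta:R\Gamma(Z',\Lambda(a))\to\Lambda$ be a morphism in $D(\Lambda)$, and let $\theta^0\in\Lambda(-a)$ be its effect on $H^0=\Lambda(a)$. Then $\theta_*(c_1(\xi)^a)=\theta^0x^a$ in $H^{2a}(\mu,\Lambda)$.
\end{lemma}

\begin{proof}
By \eqref{selfinj}, $\theta$ is restriction to the geometric point followed by $\theta^0$.
\end{proof}

\subsection{Abelian varieties and hermitian lattices}\label{sec-ab}

By a \emph{family} we mean an abelian scheme in characteristic zero with an action of $\OC_F$ and a principal polarization inducing $c$ on $\OC_F$.

Zarhin's trick turns other polarizations into principal ones. Suppose that $A$ has a polarization $\lambda$ inducing $c$, with kernel killed by $N$. By the four squares theorem there is $\alpha\in M_4(\Z)$ with $\alpha^t\alpha\equiv-1\bmod N$. The graph of $\alpha$ on $(\ker\lambda)^4$ is $\OC_F$-stable and maximal isotropic in $(\ker\lambda)^8$. So the quotient $A^\sharp$ of $A^8$ by this graph is a family, and $\Lie A^\sharp=(\Lie A)^{\oplus8}$. The same construction works with $\OC_{F_m}$ in place of $\OC_F$.

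We use the main theorem of complex multiplication in the following form. Let $\Phi$ be a CM type of $F_m$. Extend each embedding $\phi:F_m\to\Qb$ to an element $w_\phi\in G_\Q$, in such a way that $w_{c\phi}=cw_\phi$. Tate's half transfer
$$T_\Phi(\sigma)=\prod_{\phi\in\Phi}w_{\sigma\phi}^{-1}\,\sigma\,w_\phi\in G_{F_m}^{ab},\qquad\sigma\in G_\Q,$$
does not depend on these choices.

\begin{propo}[Tate, Deligne; see \cite{De} and \cite{Mi2} \S1]\label{prop-CM}
Let $A/\Qb$ have complex multiplication by $F_m$ of type $\Phi$. Choose bases of $H_1(A,\Q)$ and $H_1({}^\sigma\!A,\Q)$ over $F_m$. Then the map induced by $\sigma$ on adelic Tate modules is multiplication by a finite id\`ele whose Artin symbol, in the geometric normalization, is $T_\Phi(\sigma)$.
\end{propo}

Let $\PC$ be the groupoid of finite projective $\OC_F$-modules. Let $\HC$ be the groupoid of pairs $(M,\psi)$, where $M\in\PC$ and $\psi:M\times M\to\Z$ is a perfect alternating form with $\psi(bu,v)=\psi(u,\bar bv)$ for $b\in\OC_F$. The $\OC_F$-linear complex structures on $M\otimes\mathbb R$ which are polarized by $\psi$ form a contractible space. Hence $\HC$ is the homotopy type of the complex points of the moduli stack $\mathcal A$ of families. This stack is a disjoint union of Deligne--Mumford stacks of finite type.

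Both groupoids are symmetric monoidal under direct sum. Let $\mathbf K$ and $\mathbf{GW}$ be their group completions, viewed as connective spectra. The hyperbolic functor $\mathrm{hyp}:\PC\to\HC$ sends $M$ to $M\oplus\Hom_\Z(M,\Z)$.

\begin{propo}\label{prop-GW}
The homotopy groups of $\mathbf K$ and $\mathbf{GW}$ are finitely generated after localization at $l$. The cokernel of
$\mathrm{hyp}:\pi_{2a}(\mathbf K;\Lambda)\to\pi_{2a}(\mathbf{GW};\Lambda)$
has order at most $m^f$.
\end{propo}

\begin{proof}
By \cite[Theorem 1]{CDH} there is a fibre sequence $\mathbf K_{hC_2}\to\mathbf{GW}\to\mathbf L$. Since $\OC_F$ is a Dedekind ring, the homotopy groups of $\mathbf L$ in non negative degrees are the periodic symmetric $L$-groups of $\OC_F$ for our duality (\emph{loc.\ cit.}).

After inverting $2$ these groups agree with those of $F$, by Ranicki's argument \cite[\S3.6]{Ra}. Namely, the relative groups are the $L$-groups of perfect complexes with finite homology. They are sums over $p$ of modules over the Witt ring of $\Z_p$, in which $8=0$.

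The odd $L$-groups of $F$ vanish. The even ones are Witt groups of hermitian or skew-hermitian forms over $F/F^+$. After inverting $2$, the signatures identify them with $\Z[1/2]^f$. So $\pi_{2a}(\mathbf L;\Lambda)$ has order $m^f$. Finally $\mathbf K\to\mathbf K_{hC_2}$ has a section after inverting $2$, and the groups $K_i(\OC_F)$ are finitely generated by Quillen's theorem.
\end{proof}

\section{A reciprocity law for abelian schemes}\label{sec-rec}

In this section $F$ may be any CM field satisfying \eqref{hyp}. Let $S$ be a finite set of finite places of $F$ containing those above $l$. Put
$$Z=\Spec\OC_F[1/S],\qquad F_S=\prod_{v\in S}F_v,\qquad\partial Z=\Spec F_S,$$
and fix a class $s\in H^1(Z,\Lambda(-a))$, represented by a cocycle of $G_F$ also denoted $s$.

\subsection{A relative characteristic class}

Let $R\Gamma_c(Z,\cdot)$ be the fibre of $R\Gamma(Z,\cdot)\to R\Gamma(\partial Z,\cdot)$. The complex $R\Gamma_c(Z,\Lambda(1))$ has no cohomology above degree $3$, and its $H^3$ is $\Lambda$ \cite[II.2--3]{Mi1}. Cup product with $s$ therefore gives a morphism
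$$\textstyle\int_s:R\Gamma_c(Z,\Lambda(j))\longrightarrow R\Gamma_c(Z,\Lambda(1))[1]\longrightarrow\Lambda[-2].$$

Let $U_r=\prod_{v\in S}GL_r(\OC_v)$ and $\widehat\PC=\coprod_r\mathrm BU_r$. The cohomology of $\widehat\PC$ means the continuous cohomology of the profinite groups $U_r$. Completion at $S$ defines a map $\PC\to\widehat\PC$. Let $\partial Z\,\widehat\times\,\widehat\PC$ be the simplicial scheme whose term in degree $n$ is $\coprod_r\Spec C(U_r^n,F_S)$, where $C$ denotes continuous functions. It carries a tautological vector bundle.

\begin{lemma}
We have $R\Gamma(\partial Z\,\widehat\times\,\widehat\PC,\Lambda(j))=R\Gamma\bigl(\widehat\PC,R\Gamma(\partial Z,\Lambda(j))\bigr)$.
\end{lemma}

\begin{proof}
The right side is the cohomology of the analogous simplicial scheme built from locally constant functions. So it suffices to show, for a profinite set $T$, that the inclusion of the locally constant functions in $C(T,F_v)$ induces an isomorphism in \'etale cohomology. Both spectra map to $T$, and we may compare the direct images on stalks. At a point of $T$ we have to compare $F_v$ with the ring of germs of continuous functions. That ring is a henselian local ring with residue field $F_v$, so the two have the same cohomology.
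\end{proof}

The tautological bundles on $Z\times\PC$ and on $\partial Z\,\widehat\times\,\widehat\PC$ agree on $\partial Z\times\PC$. They define a bundle on the homotopy pushout $\mathcal T$, and hence a class $\nu_j\in H^{2j}(\mathcal T,\Lambda(j))$. By the lemma there is an exact triangle
$$R\Gamma\bigl(\widehat\PC,\PC;R\Gamma_c(Z,\Lambda(j))\bigr)\longrightarrow R\Gamma\bigl(\widehat\PC,R\Gamma(Z,\Lambda(j))\bigr)\longrightarrow R\Gamma(\mathcal T,\Lambda(j)).$$
Here, as below, the cohomology of a pair is the fibre of the pull-back map.

\begin{defin}
Let $b_s\in H^{2a+1}(\widehat\PC,\PC;\Lambda)$ be the image under $\int_s$ of the coboundary of $\nu_j$. Let $\lambda_s$ be the image of $b_s$ in $H^{2a+1}(\widehat\PC,\Lambda)$.
\end{defin}

\begin{lemma}\label{lem-b}
(i) The pull-back of $b_s$ under the direct sum $(\widehat\PC\times\widehat\PC,\PC\times\PC)\to(\widehat\PC,\PC)$ is the sum of its pull-backs under the two projections.

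(ii) If $s$ is trivial at every $v\in S$, then $\lambda_s=0$.
\end{lemma}

\begin{proof}
Point (i) is the additivity of $\nu_j$. For (ii), the image of the coboundary of $\nu_j$ in $H^{2j+1}(\widehat\PC,R\Gamma_c(Z,\Lambda(j)))$ comes from $H^{2j}(\widehat\PC,R\Gamma(\partial Z,\Lambda(j)))$. The composite of $R\Gamma(\partial Z,\Lambda(j))[-1]\to R\Gamma_c(Z,\Lambda(j))$ with $\int_s$ factors through the cup product with $s_{|\partial Z}=0$.
\end{proof}

Let $X$ be a Deligne--Mumford stack of finite type over $\Qb$, and $A\to X$ an abelian scheme with an action of $\OC_F$. Its Tate module $T_SA=\prod_{v\in S}T_vA$ defines a map from the \'etale topos $X_{et}$ to $\widehat\PC$. The local system $H_1(A,\Z)$ lifts this map to $\PC$ over $X(\C)$.

For $\sigma\in G_\Q$, the conjugate ${}^\sigma\!X$ has the same \'etale topos, and $\sigma$ identifies $T_SA$ with $T_S{}^\sigma\!A$. We obtain a map of pairs
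\begin{equation}\label{pairs}
\bigl(X_{et},\ X(\C)\sqcup{}^\sigma\!X(\C)\bigr)\longrightarrow(\widehat\PC,\PC).
\end{equation}
By Artin's comparison theorem, the group $H^{2a+1}$ of the source is the quotient of $H^{2a}(X,\Lambda)^2$ by the diagonal. We identify it with $H^{2a}(X,\Lambda)$ by $(y,y')\mapsto y'-y$.

\begin{defin}
Let $\delta_\sigma(A)\in H^{2a}(X,\Lambda)$ be the pull-back of $b_s$ under \eqref{pairs}.
\end{defin}

This class commutes with base change. By lemma \ref{lem-b} it satisfies $\delta_\sigma(A\times A')=\delta_\sigma(A)+\delta_\sigma(A')$.

\begin{lemma}\label{lem-descent}
Suppose that $(X,A)$ has a model $(X_0,A_0)$ over $F$. Suppose also that $T_SA_0$ comes from a torsor on $X_0$ under an open subgroup $U\subset U_r$ on which $\lambda_s$ vanishes. Then there is $z\in H^{2a}(X,\Lambda)$ such that $\delta_\sigma(A)=\sigma^{-1}z-z$ for all $\sigma\in G_F$.
\end{lemma}

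\begin{proof}
The pull-back of $b_s$ to $H^{2a+1}(\mathrm BU,X(\C);\Lambda)$ maps to $0$ in $H^{2a+1}(U,\Lambda)$. So it is the coboundary of a class $z\in H^{2a}(X(\C),\Lambda)$. For $\sigma\in G_F$, the model identifies ${}^\sigma\!X$ with $X$ over $X_0$, and \eqref{pairs} factors through the pair $(\mathrm BU,X(\C))$. Thus $\delta_\sigma(A)$ is the coboundary of $(z,z)$. Transported to $X_{et}$, the second copy of $z$ becomes $\sigma^{-1}z$.
\end{proof}

\subsection{Abelian varieties with complex multiplication}

Extend each $\tau:F\to\Qb$ to an element $u_\tau\in G_\Q$, with $u_{\mathrm{id}}=1$ and $u_{c\tau}=cu_\tau$. For $\sigma\in G_\Q$ put
$$s_\tau(\sigma)=u_\tau\cdot s\bigl(u_\tau^{-1}\sigma^{-1}u_{\sigma\tau}\bigr)\in\Lambda(-a).$$
The law we are aiming at is
\begin{equation}\label{law}
\delta_\sigma(A)=\varepsilon\,j\sum_{\tau:F\to\Qb}s_\tau(\sigma)\,\nu_a(\Lie_\tau A).
\end{equation}
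Here $\varepsilon=\pm1$ depends only on sign conventions, and not on $A$ or $\sigma$.

An abelian variety over $\Qb$ with an action of $\OC_{F_m}$ has an action of $\mu$. It therefore defines an abelian scheme over the stack $\Bmu$.

\begin{lemma}\label{lem-CM}
Let $A/\Qb$ have an action of $\OC_{F_m}$. Suppose that $A$ is $F_m$-linearly isogenous to a product of abelian varieties with complex multiplication by $F_m$. Then \eqref{law} holds over $\Bmu$.
\end{lemma}

\begin{proof}
\emph{The left side.} Put $M_0=H_1(A,\Z)$ and $M_1=H_1({}^\sigma\!A,\Z)$. Then $\sigma$ induces an isomorphism between their profinite completions. Let $y$ be its determinant over $F_m$ with respect to rational bases; it is a finite id\`ele of $F_m$.

Let $Z^{\mathrm{dbl}}$ be the homotopy pushout of two copies of $Z$ along $\partial Z$, and define $Z'^{\,\mathrm{dbl}}$ in the same way. The cofibre of the pull-back $R\Gamma(Z,\cdot)\to R\Gamma(Z^{\mathrm{dbl}},\cdot)$ under the fold map is $R\Gamma_c(Z,\cdot)$. Write $\beta$ for the map to this cofibre.

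The modules $M_0$ and $M_1$ glue to a vector bundle $\mathcal W$ on $Z'^{\,\mathrm{dbl}}$. For $X=\Bmu$, the source of \eqref{pairs} is $\Bmu\times([0,1],\{0,1\})$. The pushout $\mathcal T$ pulls back to $Z^{\mathrm{dbl}}\times\Bmu$, with the bundle $\pi_*(\mathcal W\otimes\xi)$. By lemma \ref{lem-RR} and the projection formula,
$$\delta_\sigma(A)=\pm\int_{\pi^*s}\beta\Bigl(\sum_{i=0}^j\binom ji\,\nu_i(\mathcal W)\,c_1(\xi)^{j-i}\Bigr).$$
The term $i=0$ is pulled back under the fold map, so $\beta$ kills it. The terms $i\geq2$ vanish, since $Z'^{\,\mathrm{dbl}}$ has no cohomology above degree $3$. By lemma \ref{lem-xi}, the term $i=1$ contributes $\pm j\theta^0x^a$, where $\theta^0$ is the trace of
$$\pi^*s\cup\beta(c_1(\mathcal W))\in H^3_c(Z',\Lambda(1-a)).$$
Now $\beta(c_1(\mathcal W))$ is, up to sign, the first Chern class with compact support of the line bundle $\det M_1\otimes\det M_0^{-1}$, trivialized on the boundary by $\sigma$. This trivialized line bundle is the one attached to the id\`ele $y^{\pm1}$. The pairing of $H^1(Z',\Lambda)$ with $H^2_c(Z',\mu_m)$ is given on such classes by the Artin symbol \cite[II.3]{Mi1}. Therefore
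\begin{equation}\label{left}
\delta_\sigma(A)=\pm\,j\,s(\Art y)\,x^a,
\end{equation}
where $s$ is viewed as a homomorphism on $G_{F_m}$, and the sign is universal.

\emph{The right side.} The right sides of \eqref{left} and \eqref{law} are additive in $A$ and invariant under isogeny. So we may suppose that $A$ has complex multiplication by $F_m$, of some type $\Phi$.

Choose representatives in $G_F$ for $\Gal(F_m/F)$. Each embedding $\phi$ of $F_m$ is the restriction of a unique element $w_\phi=u_\tau g_\phi$, where $\tau=\phi_{|F}$ and $g_\phi$ is one of these representatives. We have $g_{c\phi}=g_\phi$, and so $w_{c\phi}=cw_\phi$. The element $t_\phi=w_\phi^{-1}\sigma^{-1}w_{\sigma\phi}$ lies in $G_{F_m}$ and satisfies
$$t_\phi\,g_{\sigma\phi}^{-1}=g_\phi^{-1}\,\bigl(u_\tau^{-1}\sigma^{-1}u_{\sigma\tau}\bigr).$$
The cocycle relation gives
$$s(t_\phi)=\omega(w_\phi)^a\,s_\tau(\sigma)+s(g_\phi^{-1})-s(g_{\sigma\phi}^{-1}).$$
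Sum this over $\phi\in\Phi$. The last two terms cancel, because $\Phi$ and $\sigma\Phi$ are both CM types and $g_{c\phi}=g_\phi$. Hence
$$-s(T_\Phi(\sigma))=\sum_{\phi\in\Phi}\omega(w_\phi)^a\,s_{\phi_{|F}}(\sigma).$$

On the other hand, $\mu$ acts on the $\phi$-eigenline of $\Lie A$ by $\zeta\mapsto\zeta^{\omega(w_\phi)}$. So
\begin{equation}\label{lie}
\nu_a(\Lie_\tau A)=\sum_{\phi\in\Phi,\ \phi_{|F}=\tau}\omega(w_\phi)^a\,x^a.
\end{equation}
Since $\Art y=T_\Phi(\sigma)$ by proposition \ref{prop-CM}, formula \eqref{left} becomes \eqref{law}.
\end{proof}

\subsection{Additive classes}

Let $\mathcal C$ be $\PC$ or $\HC$. We call $\kappa\in H^{2a}(\mathcal C,\Lambda)$ \emph{additive} if $\oplus^*\kappa=\mathrm{pr}_1^*\kappa+\mathrm{pr}_2^*\kappa$ on $\mathcal C\times\mathcal C$. Let $\Add(\mathcal C)$ be the group of additive classes.

\begin{lemma}\label{lem-add}
Let $\mathbf E$ be the group completion of $\mathcal C$. Then
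$$\Add(\mathcal C)\simeq\Hom(\pi_{2a}(\mathbf E;\Lambda),\Lambda),$$
compatibly with the functor $\mathrm{hyp}$.
\end{lemma}

\begin{proof}
Additive classes are invariant under translations. Apply the group completion theorem to $\mathcal C$ and $\mathcal C\times\mathcal C$, and dualize by \eqref{selfinj}. This identifies $\Add(\mathcal C)$ with the group of primitive classes in $H^{2a}(\Omega_0^\infty\mathbf E,\Lambda)$.

We may localize $\mathbf E$ at $l$ and truncate it to the degrees $1,\dots,2a$. As $2a<2l-3$, the result is a sum of Eilenberg--MacLane spectra. So we are reduced to the primitive classes of $K(\Pi,i)$, for $1\leq i\leq2a$ and $\Pi$ a finitely generated $\Z_{(l)}$-module.

Let $n$ be a primitive root modulo $l$. A primitive class $\kappa$ satisfies $[n]^*\kappa=n\kappa$. Up to degree $2a$, the algebra $H^*(K(\Pi,i),\F_l)$ is generated by classes of degrees $i$ and $i+1$ on which $[n]^*=n$. If $i\leq2a-2$, the eigenvalues of $[n]^*$ in degree $2a$ are therefore of the form $n^t$ with $2\leq t\leq 2a$, and they differ from $n$. By d\'evissage $[n]^*-n$ is bijective on $H^{2a}(K(\Pi,i),\Lambda)$, so there is no non zero primitive class.

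For $i=2a$ the primitive classes form $\Hom(\Pi,\Lambda)$. For $i=2a-1$ they form $\mathrm{Ext}(\Pi,\Lambda)$; when $a=1$ the extra quotient $\Hom(\wedge^2\Pi,\Lambda)$ of $H^2$ does not contribute, since $[n]^*=n^2$ on it. Thus the primitive classes are exactly the stable classes $H^{2a}(\tau_{\geq1}\mathbf E,\Lambda)$. In this range the Hurewicz map identifies that group with the dual of $\pi_{2a}(\mathbf E;\Lambda)$.
\end{proof}

A finite projective $\OC_{F_m}$-module defines a map $\Bmu\to\PC$. If it carries a perfect alternating form for which the adjoint of each $b\in\OC_{F_m}$ is $\bar b$, it defines a map $\Bmu\to\HC$. We call these maps \emph{cyclotomic}. The next proposition is the unitary counterpart of the generation of symplectic $K$-theory by CM classes in \cite{FGV}.

\begin{propo}\label{prop-detect}
An additive class on $\PC$ or on $\HC$ whose pull-back under every cyclotomic map vanishes is zero.
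\end{propo}

\begin{proof}
\emph{The groupoid $\PC$.} For this step take $Z=\Spec\OC_F[1/l]$. We first show that
\begin{equation}\label{pic}
\pi_*:\mathrm{Pic}(Z')\otimes\Lambda(a)\longrightarrow H^2(Z,\Lambda(j))\quad\text{is surjective.}
\end{equation}
The trace $H^2(Z',\Lambda(j))\to H^2(Z,\Lambda(j))$ is surjective, because $Z$ has cohomological dimension at most $2$. It factors through the coinvariants of $\Gal(F_m/F)$. The quotient of its source by $\mathrm{Pic}(Z')\otimes\Lambda(a)$ is $\mathrm{Br}(Z')[m]\otimes\Lambda(a)$. The places above $l$ are totally ramified in $F_m/F$, so $\Gal(F_m/F)$ acts trivially on $\mathrm{Br}(Z')$. It therefore acts on the quotient through $\omega^a$, and the quotient has no coinvariants. This proves \eqref{pic}.

By \eqref{selfinj}, a linear form $\chi$ on $H^2(Z,\Lambda(j))$ is a morphism $R\Gamma(Z,\Lambda(j))\to\Lambda[-2]$. Applied to $\nu_j\in H^{2j}(Z\times\PC,\Lambda(j))$, it gives a class $\kappa_\chi\in\Add(\PC)$. Let $\mathfrak a$ be an ideal of $\OC_{F_m}$. By lemmas \ref{lem-RR} and \ref{lem-xi}, the pull-backs of $\kappa_\chi$ attached to $\mathfrak a$ and to $\OC_{F_m}$ differ by $j\theta^0x^a$, where $\theta^0$ is the linear form $e\mapsto\chi(\pi_*(c_1(\mathfrak a)\otimes e))$ on $\Lambda(a)$.

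By \eqref{pic}, all cyclotomic pull-backs of $\kappa_\chi$ vanish only if $\chi=0$. In particular $\chi\mapsto\kappa_\chi$ is injective. By lemma \ref{lem-add} and proposition \ref{prop-K}(i), its source and target have the same order. So every additive class is some $\kappa_\chi$, and the claim follows for $\PC$.

\emph{The groupoid $\HC$.} Let $\kappa\in\Add(\HC)$ vanish on all cyclotomic maps. The functor $\mathrm{hyp}$ takes cyclotomic maps to cyclotomic maps, so $\mathrm{hyp}^*\kappa=0$ by the first step. By lemma \ref{lem-add} and proposition \ref{prop-GW}, the kernel of $\mathrm{hyp}^*$ on $\Add(\HC)$ has order at most $m^f$.

Fix a CM type $\Psi$ of $F$. For $t\in\Lambda(-a)^\Psi$ consider the additive class
$$\kappa_t=\sum_{\tau\in\Psi}t_\tau\,\nu_a(\Lie_\tau).$$
On a hyperbolic lattice the summand $M$ is Lagrangian, so the Lie algebra is isomorphic to $M\otimes_\Z\C$ as a topological bundle with $\OC_F$-action. Thus $\mathrm{hyp}^*\kappa_t=0$ by lemma \ref{lem-flat}.

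Given $\tau\in\Psi$, choose a CM type $\Phi$ of $F_m$ with exactly one element above $\Psi$, that element lying above $\tau$. Apply Zarhin's trick to a polarized abelian variety of type $\Phi$ with an action of $\OC_{F_m}$. This gives a cyclotomic map under which, by \eqref{lie}, $\kappa_t$ pulls back to a unit times $t_\tau x^a$. So all cyclotomic pull-backs of $\kappa_t$ vanish only if $t=0$. In particular the $m^f$ classes $\kappa_t$ are distinct, and they exhaust the kernel of $\mathrm{hyp}^*$. Hence $\kappa=\kappa_t$ for some $t$, and then $t=0$.
\end{proof}

\begin{propo}[Reciprocity law]\label{prop-law}
Formula \eqref{law} holds for every family over a Deligne--Mumford stack of finite type over $\Qb$, and every $\sigma\in G_\Q$.
\end{propo}

\begin{proof}
It suffices to treat the universal family over $\mathcal A$. The difference of the two sides is then an additive class on $\HC$.

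Let $(M,\psi)$ define a cyclotomic map. Decompose $M\otimes\Q$ into orthogonal $F_m$-lines. On each of them, after tensoring with $\mathbb R$, there is a unique $F_m$-linear complex structure polarized by $\psi$. The resulting abelian variety is isogenous to a product of abelian varieties with complex multiplication by $F_m$, and so is defined over $\Qb$. It gives a morphism $\Bmu\to\mathcal A$ which realizes the cyclotomic map. By lemma \ref{lem-CM} our class pulls back to zero. We conclude by proposition \ref{prop-detect}.
\end{proof}

\section{Supersingular cycles}\label{sec-ss}

We return to the varieties $X_I$. From now on $l>d$ is unramified in $F$, and $2a\leq d-1$.

Let $p$ be a prime and $V$ a non degenerate hermitian space of dimension $2a+1$ over $\F_{p^2}$. Let $Y/\overline\F_p$ be the variety of $a$-dimensional subspaces $W$ with $W\subset W^\perp$. Here $W^\perp$ is the kernel of the map $V\otimes\OC\to(W^{(p)})^\vee$ given by the form. The Deligne--Lusztig variety $Y$ is smooth and projective of dimension $a$ \cite{VW}. Put $u=c_1(W)$, where $W$ is now the tautological bundle.

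\begin{lemma}\label{lem-DL}
If $-p$ is a primitive root modulo $l$, then $\int_Yu^a$ is prime to $l$.
\end{lemma}

\begin{proof}
The trivial bundle $V\otimes\OC$ has a filtration with graded pieces $W$, the line bundle $\mathcal M=W^\perp/W$, and $(W^{(p)})^\vee$. Hence
$$\bigl(1+(-p)^i\bigr)\,\nu_i(W)+c_1(\mathcal M)^i=0\qquad(i\geq1).$$
For $i=1$ this gives $c_1(\mathcal M)=(p-1)u$. For $i\leq a$ the number $1+(-p)^i$ is prime to $l$, because $a<(l-1)/2$. So $\nu_i(W)$ is an $l$-integral multiple of $u^i$. By Newton's identities, $c_a(W^\vee)$ is an $l$-integral multiple of $u^a$. It remains to see that its degree is prime to $l$.

An anisotropic vector $v\in V$ defines a section of $W^\vee$. Its zero scheme consists of the subspaces $W$ of $v^\perp$ which equal their own orthogonal in $v^\perp$. This is the fixed scheme of an endomorphism of the Grassmannian with zero differential, so it is reduced. Its points are the maximal isotropic subspaces of the $2a$-dimensional hermitian space $v^\perp$ over $\F_{p^2}$. Therefore
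$$\int_Yc_a(W^\vee)=\prod_{i=1}^a\bigl(1+p^{2i-1}\bigr)=\prod_{i=1}^a\bigl(1-(-p)^{2i-1}\bigr).$$
This is prime to $l$, since $2a-1<l-1$.
\end{proof}

\rem exact values of such Chern numbers are computed by Li and Zhang \cite{LZ} in their work on Kudla--Rapoport cycles.

\begin{propo}\label{prop-nonzero}
For every level $I$ and every geometric component $X^0$ of $X_I$, there is a linear form $H^{2a}(X^0,\Z_l(a))\to\Z_l$ which takes $h^a$ to a unit. In particular $h^a$ has order exactly $m$ in $H^{2a}(X^0,\Lambda(a))$.
\end{propo}

\begin{proof}
The Galois closure of $F$ is linearly disjoint from $\Q(\mu_l)$. By Chebotarev's theorem there is an odd prime $p\neq l$ such that:
\begin{itemize}
\item $p$ splits completely in $F^+$ and is inert in $E$;
\item $-p$ is a primitive root modulo $l$;
\item the PEL datum is unramified at $p$, and $I=I^pI_p$ with $I_p$ hyperspecial.
\end{itemize}
Kottwitz's moduli scheme at $p$ is smooth and projective \cite[\S5]{Kot}. Its generic fibre is a disjoint union of copies of $X_I$, whose universal abelian schemes differ only by the polarization \cite[\S8]{Kot}. The bundle $\mathcal L$ extends to it by Morita equivalence. By smooth and proper base change we may work on the geometric special fibre.

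The basic locus is not empty \cite[Theorem 1.6]{ViW}. It is stable under the Hecke action away from $p$, which is transitive on the components of each copy \cite[Lemma 2.2.5]{Kis}. So we may suppose that the special fibre $\overline X{}^0$ of $X^0$ contains a basic point.

After Morita equivalence, the $p$-divisible group at this point is a product, over the places of $F^+$ above $p$, of unitary $p$-divisible groups. Exactly one factor has signature $(1,d-1)$, and $\mathcal L$ is the rank one part of its Lie algebra. Let $\mathcal N$ be the Rapoport--Zink space of that factor. Changing this factor by quasi-isogenies which preserve the polarization gives a morphism from the open and closed part $\mathcal N_0\subset\mathcal N$ of height zero to the moduli scheme \cite[Chapter 6]{RZ}.

Since $a\leq(d-1)/2$, the space $\mathcal N_0$ contains a closed Bruhat--Tits stratum of dimension $a$, which is projective and irreducible \cite[Theorem A]{VW}. After a Hecke translation away from $p$, it maps to $\overline X{}^0$. It has the following description in \cite{VW}. There are two fixed graded Dieudonn\'e lattices $N^-\subset N^+$, and the Verschiebung $\mathbf V$ maps $N_1^\pm$ onto $N_0^\pm$. The space $V=N_1^+/N_1^-$ is hermitian of dimension $2a+1$, and the polarization puts it in duality with $N_0^+/N_0^-$. The points of the stratum are the Dieudonn\'e lattices $M=M_0\oplus M_1$ of $\mathcal N_0$ lying between $N^-$ and $N^+$. The subspace $M_0/N_0^-$ is the annihilator of $W=M_1/N_1^-$, and $M\mapsto W$ identifies the stratum with $Y$.

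We only use this identification on perfections, where Dieudonn\'e theory works in families and \'etale cohomology is unchanged. There
$$\mathcal L=M_0/\mathbf VM_1=(M_0/N_0^-)\big/\mathbf VW.$$
The annihilator of $W$ has first Chern class $u$. The bundle $\mathbf VW$ is the inverse Frobenius twist of $W$, and has first Chern class $u/p$. So $h$ pulls back to $(1-p^{-1})u$.

Now $p\not\equiv1\bmod l$, because $-1$ is not a primitive root modulo $l\geq5$. By lemma \ref{lem-DL}, integration over $Y$ takes $h^a$ to a unit. The last assertion follows because $H^{2a}(X^0,\Z_l(a))/m$ embeds in $H^{2a}(X^0,\Lambda(a))$.
\end{proof}

\section{Torsion classes and completed cohomology}

\begin{propo}\label{prop-z}
Let $s$ be a cocycle whose class in $H^1(F,\Lambda(-a))$ is odd. For every small enough level $I$, and for every level if $s\in\Sel_a$, there is a class $z_s\in H^{2a}(X_{I,\Qb},\Lambda)$ such that
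$$\sigma(z_s)-z_s=s(\sigma)\,h^a\qquad\text{for all }\sigma\in G_F.$$
\end{propo}

\begin{proof}
Changing $s$ by a coboundary amounts to changing $z_s$ by a multiple of $h^a$. So we may suppose that $s^c=(-1)^{a+1}s$. Let $S$ consist of the places above $l$ and those where $s$ is ramified.

Fix a level $I_0$, and let $A$ be the pull-back of the family $A_{I_0}^\sharp$ to $X_I$, for $I\subset I_0$. The class $\lambda_s$ is a continuous cohomology class of positive degree, so it vanishes on an open subgroup $U$ of $U_r$. For $I$ small enough, the level structure reduces the structure group of $T_SA$ to $U$. If $s\in\Sel_a$, then $\lambda_s=0$ by lemma \ref{lem-b}, and we may take $I=I_0$ to be any level. In both cases lemma \ref{lem-descent} gives a class $z$ with $\sigma^{-1}z-z=\delta_\sigma(A)$.

We compute $\delta_\sigma(A)$ by proposition \ref{prop-law}. The Hodge filtration and the polarization exhibit the flat bundle $H_1(A,\Z)\otimes_\tau\C$ as an extension of $\Lie_\tau A$ by $(\Lie_{c\tau}A)^\vee$. By lemma \ref{lem-flat},
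$$\nu_a(\Lie_{c\tau}A)=(-1)^{a+1}\nu_a(\Lie_\tau A).$$
So the terms $\tau\neq\mathrm{id},c$ in \eqref{law} vanish, while $\nu_a(\Lie_{\mathrm{id}}A)=8d\,h^a$. For $\sigma\in G_F$ we have $s_{\mathrm{id}}(\sigma)=s(\sigma^{-1})$ and $s_c(\sigma)=s^c(\sigma^{-1})$. Hence
$$\sigma^{-1}z-z=8\varepsilon jd\,\bigl(s+(-1)^{a+1}s^c\bigr)(\sigma^{-1})\,h^a=16\varepsilon jd\;s(\sigma^{-1})\,h^a.$$
The integer $16jd$ is prime to $l$, and we take $z_s=z/(16\varepsilon jd)$.
\end{proof}

\begin{corol}\label{coro-main}
The theorem of the introduction holds.
\end{corol}

\begin{proof}
Suppose $2a<d-d_1$. By proposition \ref{prop-clozel}, the quotient of $H^{2a}(X^0,\Z_l(a))$ by its torsion has rank one. By proposition \ref{prop-nonzero}, it is generated by $h^a$. The coefficient sequence $\Z_l\to\Q_l\to D$ therefore gives an exact sequence of $G_{F'}$-modules
\begin{equation}\label{ses}
0\longrightarrow D(-a)\xrightarrow{\ h^a\ }H^{2a}(X^0,D)\longrightarrow H^{2a+1}(X^0,\Z_l)_{\mathrm{tor}}\longrightarrow0.
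\end{equation}
We define $\partial$ as its connecting homomorphism.

Let $s$ be an odd class, killed by $m$. Let $t$ be the image of $z_s$ in $H^{2a+1}(X^0,\Z_l)_{\mathrm{tor}}$. By proposition \ref{prop-z}, the class $t$ is invariant and $\partial t$ is the restriction of $s$ to $F'$. If $s\neq0$, this restriction is non zero by lemma \ref{lem-res}, since $F'\subset F^{ab}$. The sequence \eqref{ses} is compatible with pull-back to smaller levels. So the same argument shows that $t$ remains non zero at those levels. This proves (ii).

For (i), restrict \eqref{ses} to $G_{F^{ab}}$ and trivialize the Tate twists. Its connecting homomorphism maps a subgroup of $H^{2a+1}(X^0,\Z_l)_{\mathrm{tor}}$ to $\Hom(G_{F^{ab}},D)$. For $b\leq a$ and $s\in\Sel_b$, the class $h^{a-b}z_s$ shows that the image contains the restriction of $s$. By lemma \ref{lem-res}, the group $\bigoplus_{b\leq a}\Sel_b$ is thus a subquotient of the finite abelian group $H^{2a+1}(X^0,\Z_l)_{\mathrm{tor}}$. It is therefore isomorphic to a subgroup. Its order is given by proposition \ref{prop-K}(ii).
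\end{proof}

\rem Hecke operators commute with $G_F$ and act on $h^a$ by their degree. So $z_s$ may be replaced by its component at the maximal ideal of the trivial representation. This ideal therefore supports torsion at every level as soon as $l$ divides one of the $L$-values in the theorem. Such torsion is the input of the level raising theorem of \cite{B1}.

\medskip

The last two results do not use proposition \ref{prop-clozel}, and hold up to the middle degree for every $d$.

\begin{corol}\label{coro-poly}
Let $s_i\in H^1(F,\F_l(-a_i))$, for $1\leq i\leq n$, be odd classes with $2\leq 2a_i\leq d-1$. Suppose that those with the same $a_i$ are linearly independent. Let $I$ be a level at which all the classes $z_{s_i}$ exist. Then, on each component $X^0$, the monomials in $h,z_{s_1},\dots,z_{s_n}$ of cohomological degree at most $d-1$ are linearly independent in $H^*(X^0,\F_l)$.
\end{corol}

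\begin{proof}
By lemma \ref{lem-res}, the map $(s_i):G_{F^{ab}}\to\F_l^n$ is surjective. So the space of polynomial relations of degree $2a\leq d-1$ is stable under all substitutions $z_{s_i}\mapsto z_{s_i}+t_ih^{a_i}$ with $t_i\in\F_l$. These substitutions form an $l$-group. If the space were non zero, it would therefore contain a non zero invariant polynomial. This polynomial has degree $<l$ in each $z_{s_i}$, so it is a multiple of $h^a$. That contradicts proposition \ref{prop-nonzero}.
\end{proof}

Recall that the completed cohomology of tame level $I^l$ is
$$\widetilde H^i_{I^l}=\varprojlim_m\ \varinjlim_{I_l}\ H^i(X_{I^lI_l,\Qb},\Z/m).$$
By Tate's Euler characteristic formula, the odd part of $H^1(\OC_F[1/l],\Z_l(-b))$ has rank at least $f$. For each $b$ with $2\leq2b\leq d-1$, choose linearly independent odd classes $s_{b,1},\dots,s_{b,f}$ in this group.

\begin{corol}\label{coro-completed}
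For every tame level there are classes $z_{b,i}\in\widetilde H^{2b}_{I^l}$ such that
$$\sigma(z_{b,i})=z_{b,i}+s_{b,i}(\sigma)\,h^b\qquad\text{for all }\sigma\in G_F.$$
The polynomial algebra over $\Z_l$ on $h$ and the $z_{b,i}$ embeds in $\widetilde H^*_{I^l}$ in degrees at most $d-1$. In particular, $G_F$ does not act semisimply on $\widetilde H^{2a}_{I^l}\otimes\Q_l$ for $2\leq2a\leq d-1$.
\end{corol}

\begin{proof}
Take for $S$ the set of places above $l$, and apply proposition \ref{prop-z} to $s_{b,i}$ modulo $m$. The class $z$ of lemma \ref{lem-descent} is unique up to the image of $H^{2b}(U,\Lambda)$, which dies as $I_l$ shrinks. So $z$ is canonical in the direct limit. The construction of the relative class in \S\ref{sec-rec} commutes with reduction of the coefficients. Hence these classes are compatible as $m$ varies, and they define $z_{b,i}$.

By lemma \ref{lem-res}, the classes $s_{b,i}$ together map $G_{F^{ab}}$ onto an open subgroup of a power of $\Z_l$. So the $\Q_l$-space of relations of degree $2a\leq d-1$ is stable under the unipotent group of all substitutions $z_{b,i}\mapsto z_{b,i}+t_{b,i}h^b$. If it were non zero it would contain $h^a$. But $h^a$ is not torsion in $\widetilde H^{2a}_{I^l}$, by proposition \ref{prop-nonzero}. Finally, $z_{a,1}$ and $h^a$ span a non split extension of $\Q_l$ by $\Q_l(-a)$.
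\end{proof}

\rem for $SL_N$ with $N$ large compared to the degree, polynomial algebras of $K$-theoretic origin in completed cohomology were found by Calegari \cite{Cal}. Corollary \ref{coro-completed} gives such an algebra for cocompact lattices of real rank one, up to the middle degree, together with its Galois action.

\end{document}
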